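\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eqdf}{\overset{\mathrm{def}}{=}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\fix}{\#\mathrm{fix}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\title{Stable characters and random Cayley graphs of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many random permutations are needed to make the Cayley graph of
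$S_n$ an expander. The Alon--Roichman theorem gives $O(n\log n)$, and we show
that $O(\log\log n)$ are enough. We also show that, for every $\delta>0$, a
bounded number of random permutations have a spectral gap on $k$--tuples for
all $k\le n^{1-\delta}$. One step of the proof is valid in every compact group,
and shows that $O(\log\log d)$ random elements have a spectral gap in any given
non--trivial irreducible representation of dimension $d$. This matches lower
bounds of Lovett--Moore--Russell and Zhao, and so gives the sharp quantitative
answer to a question of Wigderson.
\end{abstract}

\section{Introduction}

For a tuple $h=(h_1,\dots,h_r)$ of elements of a group $G$ and a unitary
representation $\rho$ of $G$, consider the operator norm
\[
\Theta(h,\rho)\eqdf\Big\|\frac1r\sum_{i=1}^r\rho(h_i)\Big\|.
\]
When $G$ is finite, we call $h$ \emph{$\eps$--expanding} if
$\Theta(h,\rho)\le\eps$ for every non--trivial irreducible $\rho$. All
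non--trivial eigenvalues of the simple random walk on the Cayley graph of $h$
then lie in $[-\eps,\eps]$. Alon and Roichman \cite{AR} proved that
$O_\eps(\log|G|)$ random elements of any finite group are $\eps$--expanding with
high probability. For $G=S_n$ this asks for order $n\log n$ permutations. Kassabov
\cite{Kassabov} constructed expanding tuples of bounded size in $S_n$, and it is
a well known problem to decide how many \emph{random} permutations are needed,
the expected answer being a constant (see \cite[\S2]{Magee} and
\cite[\S1.4]{HP}). We know of no earlier proof that even $n^{0.99}$ are enough.
Our main result is the following.

\begin{thm}\label{thm:cayley}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $G$ be
$S_n$ or $\Alt(n)$, let $r\ge C_\eps\log\log n$, and let $h\in G^r$ be uniformly
random. Then $h$ is $\eps$--expanding with probability tending to $1$ as
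$n\to\infty$.
\end{thm}

In particular, these Cayley graphs have diameter and mixing time $O(n\log n)$.
We stress that we do not reach bounded $r$ in Theorem \ref{thm:cayley}, and that
case remains open. We do reach bounded $r$ for all representations of dimension
at most $\exp(n^{1-\delta})$. To state this, define the \emph{level} of the
irreducible representation indexed by $\lambda\vdash n$ to be
$n-\max(\lambda_1,\lambda_1')$, where $\lambda_1$ and $\lambda_1'$ are the
lengths of the first row and column. Only the trivial and sign representations
have level $0$. For $1\le k\le n$, put
\[
\Lambda(n,k)\eqdf\log\Big(2+\frac{\log n}{\log(2n/k)}\Big).
\]
This increases with $k$. It is at most $\log(2+1/\delta)$ if
$k\le n^{1-\delta}$, and it is $O(\log\log n)$ if $k=n$.

\begin{thm}\label{thm:levels}
For every $\eps>0$ there is $C_\eps$ with the following property. Let
$1\le k\le n$, let $r\ge C_\eps\Lambda(n,k)$, and let $h$ be uniformly random in
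$S_n^r$ or in $\Alt(n)^r$. With probability tending to $1$ as $n\to\infty$,
uniformly in $k$ and $r$, we have $\Theta(h,\rho)\le\eps$ for every irreducible
representation $\rho$ of $S_n$ whose level lies in $[1,k]$.
\end{thm}

The last step in the proof of Theorem \ref{thm:levels} uses nothing about $S_n$,
and it settles a problem about arbitrary groups. Wigderson asked whether boundedly
many random elements always make $\Theta(h,\rho)$ small for a \emph{single}
non--trivial irreducible $\rho$. Lovett, Moore and Russell \cite{LMR} showed that
$\Omega(\log\log|G|)$ elements can be necessary. Zhao \cite{Zhao} showed that, in
affine groups over prime fields, there is a $\rho$ for which \emph{every} set of
$o(\log\log|G|)$ elements has $\Theta=1-o(1)$. To our knowledge, the best general
upper bound has been $O(\log\dim\rho)$, which comes from matrix concentration
\cite{AW,LR,LS}. We show that the lower bound is the truth.

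\begin{thm}\label{thm:general}
There is an absolute constant $C$ with the following property. Let $\rho$ be a
non--trivial irreducible representation of dimension $d$ of a compact group $G$,
let $h\in G^r$ be Haar random, and let $0<\beta\le\frac12$. With probability at
least $1-\beta$,
\[
\Theta(h,\rho)\le C\sqrt{\frac{\log(r/\beta)+\log\log(3d)}{r}}.
\]
\end{thm}

We borrow one step from the method that Cassidy \cite{Cas26} uses to bound
integrals of stable characters against a surface relation. He projects onto a
stable representation, so that its character becomes a trace on $k$--tuples. He
then integrates the permutations combinatorially, which glues paths together, and
he controls the gluings by taking the word to be as short as possible. In
\cite{Cas26}, $k$ is fixed. We use the projection step with $k$ almost as
large as $n$, and we bound expected traces of reduced words whose letters are separated by arbitrary fixed
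permutations. This allows us to freeze most of the generators and integrate over
a few new ones at a time.

\subsection{Applications: Schreier graphs and class numbers}

We first deduce Theorem \ref{thm:cayley}.

\begin{proof}[Proof of Theorem \ref{thm:cayley}]
Take $k=n$ in Theorem \ref{thm:levels}. Every non--trivial irreducible
representation of $\Alt(n)$ occurs in the restriction of a representation of
positive level. For $S_n$ only the sign remains, and
$\frac1r\sum_i\mathrm{sgn}(h_i)\to0$ in probability because $r\to\infty$.
\end{proof}

\begin{cor}\label{cor:tuples}
For all $\eps,\delta>0$ there is $r=O_\eps(\log(2+1/\delta))$ such that the
following holds for uniformly random $h\in S_n^r$, with probability tending to
$1$. For every $k\le n^{1-\delta}$, the simple random walk on the Schreier graph
of $h$ on $k$--tuples of distinct points has all its non--trivial eigenvalues in
$[-\eps,\eps]$.
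\end{cor}

\begin{proof}
The permutation representation contains the trivial representation once. For
large $n$, its other constituents have level in $[1,k]$, by Young's rule.
\end{proof}

In the next corollary, the number $\mathrm{cl}(G)$ of conjugacy classes replaces
$|G|$ in the Alon--Roichman theorem.

\begin{cor}
Let $G$ be a non--trivial finite group. If $r\ge C_\eps\log\mathrm{cl}(G)$, then
a uniformly random $h\in G^r$ is $\eps$--expanding with probability at least
$1-1/\mathrm{cl}(G)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:general} with $\beta=\mathrm{cl}(G)^{-2}$ to each
non--trivial irreducible representation. Pyber \cite{Pyber} proved that
$\mathrm{cl}(G)\ge c\log_2|G|/(\log_2\log_2|G|)^8$ for $|G|\ge4$, with $c>0$
absolute. Hence $\log\log(3|G|)=O(\log\mathrm{cl}(G))$.
\end{proof}

\subsection{Related work and further questions}

\subsubsection*{Actions on tuples}

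For fixed $k$, a spectral gap on $k$--tuples was found by Friedman, Joux,
Roichman, Stern and Tillich \cite{FJRST}, and the optimal gap by Chen,
Garza-Vargas, Tropp and van Handel \cite{CGTV}. The result closest to Theorem
\ref{thm:levels} is due to Cassidy \cite{Cas24}. He obtains the optimal gap, for
every $r\ge2$, when $k\le n^\alpha$ and $\alpha$ is a small absolute constant.
Corollary \ref{cor:tuples} allows every $\alpha<1$, but needs more generators and
does not give the optimal gap. For fixed $k$, bounds on the expected stable
characters of a word are given in \cite{HP,Cas24,TaShma}.

\subsubsection*{Cayley graphs}

For two random generators of $S_n$, Helfgott, Seress and Zuk \cite{HSZ} proved
that the diameter is $n^2(\log n)^{O(1)}$ and the mixing time is
$n^3(\log n)^{O(1)}$. For finite simple groups of Lie type and bounded rank,
random pairs give expanders by work of Breuillard, Green, Guralnick and Tao
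\cite{BGGT}.

\subsubsection*{Ideas from other sources}

Exposing random permutations along trajectories goes back to Broder and Shamir
\cite{BS}. It is used for long words in \cite{Eberhard}, and trajectories of words
with constants are studied in \cite{ST}. Lemma \ref{lem:heat} is a version of the
standard passage from expansion of small sets to heat kernel bounds; see
\cite{GMT,ABS}. The plan of first showing that large eigenvalues are rare, and
then that they are absent, is that of Sarnak and Xue \cite{SX}. They use
multiplicities for the second step, and we use Lemma \ref{lem:square}. As far as
we know, Lemmas \ref{lem:square} and \ref{lem:prune} are new.

\subsubsection*{Bounded degree}

Our argument passes from $k$--tuples to longer tuples in stages. Each stage
replaces $n/k$ by a fixed power of itself and uses up a bounded number of
generators. The power comes from the error term in Lemma \ref{lem:words}, which is
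only useful while the trajectories occupy a small part of $[n]$. A bound for
$r$ independent of $n$ would need a substitute for that lemma when they cover
$[n]$ many times over.

\section{Background}

\subsection{Representation theory of $S_n$}

Permutations act on $[n]=\{1,\dots,n\}$ on the right, and diagonally on tuples.
They act on functions by $(gf)(v)=f(vg)$. For a Young diagram $\lambda\vdash k$
with $\lambda_1\le n-k$, write $\lambda^+(n)=(n-k,\lambda)$. By Young's rule,
$V^{\lambda^+(n)}$ occurs in the functions on $k$--tuples of distinct points, and
does not occur in the functions on $(k-1)$--tuples. Every irreducible
representation of level $k$ is some $V^{\lambda^+(n)}$ or its twist by the sign.
So it has dimension at most $n^k$, and there are at most $2e^{3\sqrt k}$ such
representations, by the usual bound for the partition function.

For the highest levels we use the following theorem of Roichman.

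\begin{thm}[{\cite{Roichman}}]\label{thm:roichman}
There are constants $b>0$ and $0<q<1$ such that, for $n>4$, $\lambda\vdash n$ and
$g\in S_n$,
\[
\frac{|\chi^\lambda(g)|}{\chi^\lambda(1)}\le
\max\Big(\frac{\lambda_1}n,\frac{\lambda_1'}n,q\Big)^{b\,(n-\fix(g))}.
\]
\end{thm}

\subsection{The projection onto a stable representation}

Let $1\le k\le n/2$ and $\lambda\vdash k$. On the space of functions on
$k$--tuples of distinct points, let $\Q$ be the orthogonal projection onto the
$V^{\lambda^+(n)}$--isotypic subspace. An exact formula for $\Q$ was found by
Cassidy \cite{Cas23}; see \cite[Proposition 2.1]{Cas26}. We need only the
following consequence of it. We prove it directly, from the cancellation that
removes singletons in \cite[Lemma 3.3]{Cas26}.

\begin{lem}\label{lem:projection}
If exactly $a$ entries of the tuple $J$ do not appear in the tuple $I$, then
\[
|\Q(I,J)|\le\binom{n-k}{a}^{-1}\Q(I,I).
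\]
\end{lem}

\begin{proof}
The matrix $\Q$ is positive semidefinite and $S_n$--invariant, so its diagonal is
constant and bounds every entry. This is the case $a=0$. Let $a\ge1$, and choose
a coordinate of $J$ whose value does not appear in $I$. The image of $\Q$ is
orthogonal to all functions of the other $k-1$ coordinates. Hence $\Q(I,J)$ sums
to zero as the chosen coordinate runs over its allowed values. Of these values,
$n-k-a+1$ lie outside $I$, and by invariance each contributes $\Q(I,J)$. The other
$a$ values lie in $I$, and give tuples with $a-1$ entries outside $I$. The claim
follows by induction on $a$.
\end{proof}

\subsection{Traces on tuples}

For $g\in S_n$ put
\[
\tau_k(g)\eqdf\big(\fix(g)/n\big)^k,
\]
and extend $\tau_k$ linearly to $\C[S_n]$. This is the normalized trace on
$\ell^2([n]^k)$. If $\nu\in\C[S_n]$ has non--negative coefficients, then
$\tau_k(\nu)$ is non--increasing in $k$. We write $|\nu|$ for the sum of the
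coefficients, and $*$ for the involution with $g^*=g^{-1}$. For $h\in S_n^r$ and
$0\le i\le r$, put
\[
A_i\eqdf\sum_{a=1}^i(h_a+h_a^{-1})\in\C[S_n].
\]
For $t\ge0$, the coefficients of $e^{tA_i}$ are non--negative and non--decreasing
in $i$, and their sum is $e^{2it}$.

For a Hermitian $d\times d$ matrix $Y$, we write $\lmax(Y)$ for its largest
eigenvalue and $N(Y,\theta)$ for the proportion of its $d$ eigenvalues that are
strictly greater than $\theta$. We write $Y_U$ for the principal submatrix indexed
by a set $U$.

We will twice use that, for $\phi,\eta\in[0,1]$,
\begin{equation}\label{eq:binomial}
(\phi+\eta)^k\le e^{\eta k}\phi^{\lceil k/2\rceil}+(4\eta)^{k/2}.
\end{equation}
To see this, expand the left side and separate the terms in which $\phi$ has
exponent at least $k/2$ from the others.

\section{Combinatorial integration}

\subsection{From characters to traces on tuples}

We begin by comparing a character of level $k$ with $\tau_k$, uniformly in $k$.

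\begin{lem}\label{lem:character}
If $\chi$ is an irreducible character of level $k$ with $1\le k\le n/2$, then for
all $g\in S_n$,
\[
\frac{|\chi(g)|}{\chi(1)}\le\Big(\frac{\fix(g)}{n}+6\sqrt{\frac kn}\Big)^k.
\]
\end{lem}

\begin{proof}
We may assume that $\chi=\chi^{\lambda^+(n)}$ with $\lambda\vdash k$. Let $I$ be a
uniformly random $k$--tuple of distinct points. Form the graph whose vertices are
the entries of $I$, with an edge from $v$ to $vg$ whenever both are vertices. Its
Euler characteristic $a(I)$ is the number of entries of $Ig$ that do not appear in
$I$. Put $q=k/(n-k)\le1$. Since $\chi(g)/\chi(1)=\Tr(g\Q)/\Tr(\Q)$, Lemma
\ref{lem:projection} gives
\[
\frac{|\chi(g)|}{\chi(1)}\le\E_I\binom{n-k}{a(I)}^{-1}
\le\E_I\,q^{a(I)}\le\E_I\,q^{a(I)/2}.
\]
Now add the entries of $I$ to the graph one at a time. There are three cases.
\begin{itemize}
\item The new point is fixed by $g$. This has conditional probability at most
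$\fix(g)/(n-k)\le\fix(g)/n+q$, and the Euler characteristic does not change.
\item The new point is adjacent to an earlier one. This has conditional
probability at most $2q$, and the Euler characteristic drops by at most $1$.
\item Otherwise, the Euler characteristic rises by $1$.
\end{itemize}
Each step therefore multiplies the expectation by at most
$\fix(g)/n+q+2q\cdot q^{-1/2}+q^{1/2}$. Finally,
$q+3\sqrt q\le4\sqrt q\le6\sqrt{k/n}$.
\end{proof}

\subsection{Integrating words with coefficients}

Let $x_1,\dots,x_s\in S_n$ be independent and uniformly random. A \emph{letter}
is one of the $2s$ symbols $x_a^{\pm1}$. A sequence $y=(y_1,\dots,y_j)$ of
letters is \emph{reduced} if $y_{l+1}\ne y_l^{-1}$ for all $l$.

\begin{lem}\label{lem:words}
Let $y$ be reduced of length $j\ge1$, and fix $g_l,g_l'\in S_n$ for
$1\le l\le j$. Put
\[
W=g_1y_1\cdots g_jy_j,\qquad W'=g_1'y_1\cdots g_j'y_j,\qquad \eta=20j^2k/n.
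\]
Then
\[
\E\,\tau_k(W)\le\eta^k\qquad\text{and}\qquad
\E\,\tau_k(WW'^{-1})\le\Big(\prod_{l=1}^j\tau_1(g_lg_l'^{-1})+\eta\Big)^k.
\]
\end{lem}

\begin{proof}
The second expectation is the probability that $W$ and $W'$ agree at each of $k$
independent uniform points. We treat these points in turn, and reveal values of
the $x_a$ only when they are needed. Each revealed value is a labeled edge between
two points of $[n]$. Suppose that some of the $k$ points have been treated, and let
$O$ be the set of endpoints of the edges revealed so far. Then $|O|\le4j(k-1)$.

Take new independent uniform points $z_0,\dots,z_j,z_1',\dots,z_j'$, and use $z_0$
as the next starting point. For $l=1,\dots,j$, apply $g_ly_l$ to the current point
of the $W$--trajectory, and then $g_l'y_l$ to that of the $W'$--trajectory. If the
required value of $y_l$ is not yet known, propose $z_l$ for the first trajectory
and $z_l'$ for the second. Accept the proposal if it is not already a value of
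$y_l$. Otherwise choose uniformly among the values still available. This gives
each new value its correct conditional law.

Consider the sets
\[
Z_l=\{z_l,\ z_lg_{l+1},\ z_lg_{l+1}'\}\quad(0\le l<j),\qquad
Z_l'=\{z_l',\ z_l'g_{l+1}'\}\quad(1\le l<j),
\]
together with $Z_j=\{z_j\}$ and $Z_j'=\{z_j'\}$. We have listed $5j$ points. Each
is uniform, and points listed in different sets are independent. So the sets are
pairwise disjoint and disjoint from $O$, except with probability at most
\[
\frac1n\Big(\binom{5j}2+20j^2(k-1)\Big)\le\eta.
\]

Assume that they are. We claim that after $l$ steps the $W$--trajectory is at
$z_l$. We also claim that the $W'$--trajectory is at $z_l$ if
$z_{a-1}g_a=z_{a-1}g_a'$ for all $a\le l$, and is at $z_l'$ otherwise. Suppose
this holds after $l-1$ steps. Step $l$ asks for values of $y_l$ at points of
$Z_{l-1}$ or $Z_{l-1}'$. The only revealed edges meeting these sets are those of
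step $l-1$, if any. At points of these sets they determine values of
$y_{l-1}^{-1}$ only, and $y_l\ne y_{l-1}^{-1}$. Thus the requested values are
unknown, except that the two trajectories may make the same request. The proposals
meet no revealed edge, so they are accepted. This proves the claims.

The trajectories therefore end at the same point only if
$z_{l-1}g_l=z_{l-1}g_l'$ for all $l$. Without the disjointness assumption, this
event has probability $\prod_l\tau_1(g_lg_l'^{-1})$. Multiplying the resulting
conditional bounds over the $k$ starting points gives the second inequality. For
the first, take $W'=W$ and note that on the disjointness event the trajectory ends
at $z_j\ne z_0$.
\end{proof}

\begin{rem}
Reducedness plays the part of the shortest representative condition in
\cite{Cas26}, and it cannot be dropped. Take $y=(x_1,x_1^{-1},x_1)$, with
coefficients $(g,1,1)$ for $W$ and $(1,1,g)$ for $W'$. Then $W=W'$, although the
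product in the lemma vanishes if $g$ has no fixed points.
\end{rem}

\begin{cor}\label{cor:product}
Let $\nu\in\C[S_n]$ be fixed, with non--negative coefficients. Let $y$ be reduced
of length $j$, and put $T_y=\nu y_1\nu y_2\cdots\nu y_j$. If
$\eta=20j^2k/n\le1$, then
\[
\E\,\tau_k(T_yT_y^*)\le e^{\eta k}\,\tau_{\lceil k/2\rceil}(\nu\nu^*)^j
+|\nu|^{2j}(4\eta)^{k/2}.
\]
\end{cor}

\begin{proof}
Expand all $2j$ copies of $\nu$, and apply Lemma \ref{lem:words} and
\eqref{eq:binomial} to each term. The sum of the main terms factors over $l$.
\end{proof}

\subsection{The main trace estimate}

Corollary \ref{cor:product} says that reusing a few new permutations $j$ times is
almost as good as inserting $j$ independent ones. From it we will derive the next
proposition. Assume that $r\le(\log n)^{1/10}$, and put
\[
m_0\eqdf(10r)^{20},\qquad t(k)\eqdf\frac{k\log(n/k)}{100r^2}.
\]
On $1\le k\le n/m_0$, the functions $t(k)$ and $t(k)/\sqrt k$ increase, while
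$t(k)/k$ decreases. In particular, for $n$ larger than an absolute constant,
\begin{equation}\label{eq:tlarge}
t(k)\ge2\sqrt k\,(\log n)^{3/4}\qquad(1\le k\le n/m_0).
\end{equation}

\begin{prop}\label{prop:trace}
There are absolute constants $C_0,n_0$ with the following property. Let
$n\ge n_0$, let $r\le(\log n)^{1/10}$ be a multiple of a positive integer $s$, and
let $h\in S_n^r$ be uniformly random. With probability at least
$1-\exp(-(\log n)^{2/3})$, for all integers $1\le k\le n/m_0$,
\[
\tau_k\big(e^{t(k)A_r}\big)\le e^{\theta(k)t(k)},\qquad\text{where}\quad
\theta(k)\eqdf4\sqrt r+\frac{10r}{\sqrt s}+C_0s^{3/2}\Lambda(n,k).
\]
\end{prop}

In \S\ref{sec:remove} we deduce Theorem \ref{thm:levels} from this proposition.
The proposition itself is proved in \S\ref{sec:traces}.

\section{Removing exceptional eigenvalues}\label{sec:remove}

\subsection{A squaring lemma}

Let $G$ be a compact group, $\rho$ an irreducible representation of dimension $d$,
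and $h\in G^r$ Haar random. For a fourth root of unity $\omega$, put
\[
X_i=\omega\rho(h_i)+\bar\omega\rho(h_i)^*,\qquad Y_i=X_1+\dots+X_i,\qquad Y_0=0.
\]
Splitting $\sum_i\rho(h_i)$ into its real and imaginary parts shows that
\begin{equation}\label{eq:omega}
r\,\Theta(h,\rho)\le\max_\omega\lmax(Y_r).
\end{equation}
The next lemma rests on the fact that a modest rise in $\theta$ roughly squares
the proportion of eigenvalues above $\theta$.

\begin{lem}\label{lem:square}
Fix $\omega$. Let $\theta\ge0$ and $0<\delta<1$, and let $J\ge1$ be an integer
with $\delta^{2^{J-1}}<1/d$. The probability that
\[
\max_{i\le r}N(Y_i,\theta)\le\delta\qquad\text{and}\qquad
\lmax(Y_r)>\theta+6\sqrt{rJ}
\]
is at most $4r^3J\sqrt\delta$.
\end{lem}

\begin{proof}
Put $M=\sqrt{r/J}$ and $\theta_{p,i}=\theta+pM+5i/M$. Let $P_{p,i}$ project onto
the eigenvectors of $Y_i$ with eigenvalue greater than $\theta_{p,i}$, and write
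$N_{p,i}=N(Y_i,\theta_{p,i})$. Note that $N_{p,0}=0$. We claim that
\begin{equation}\label{eq:step}
N_{p+1,i+1}\le N_{p+1,i}
+\frac{4M^2}{d}\big\|P_{p,i}\,\rho(h_{i+1})P_{p,i}\big\|_{\HS}^2.
\end{equation}

Write $P=P_{p,i}$ and $X=X_{i+1}$. At most
$M^2\|PXP\|_{\HS}^2\le4M^2\|P\rho(h_{i+1})P\|_{\HS}^2$ eigenvalues of $PXP$ exceed
$1/M$. Let $v$ be a unit vector orthogonal to the corresponding eigenvectors and to
the image of $P_{p+1,i}$, and put $\zeta=\|v-Pv\|$. Since $\|X\|\le2$,
\[
\langle v,Y_iv\rangle\le\theta_{p+1,i}-M\zeta^2,\qquad
\langle v,Xv\rangle\le\langle v,PXPv\rangle+4\zeta\le\frac1M+4\zeta.
\]
As $4\zeta-M\zeta^2\le4/M$, we obtain
$\langle v,Y_{i+1}v\rangle\le\theta_{p+1,i+1}$. The min--max principle now gives
\eqref{eq:step}.

The projection $P_{p,i}$ depends only on $h_1,\dots,h_i$. By Schur's lemma, the
average of $\rho(h_{i+1})P_{p,i}\,\rho(h_{i+1})^*$ over $h_{i+1}$ is the scalar
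$N_{p,i}$. So the conditional expectation of
$d^{-1}\|P_{p,i}\,\rho(h_{i+1})P_{p,i}\|_{\HS}^2$ is $N_{p,i}^2$. Put
$L=1/(4r^2\sqrt\delta)$. By Markov's inequality, outside an event of probability
at most $rJ/L=4r^3J\sqrt\delta$, this random variable is at most $LN_{p,i}^2$ for
all $0\le p<J$ and $0\le i<r$.

Suppose this is so, and put $\delta_p=\max_{i\le r}N_{p,i}$. Summing
\eqref{eq:step} over $i$ gives
\[
\delta_{p+1}\le4rM^2L\,\delta_p^2\le\delta^{-1/2}\delta_p^2.
\]
If $\max_iN(Y_i,\theta)\le\delta$, then $\delta_0\le\delta$, and so
$\delta^{-1/2}\delta_J\le\delta^{2^{J-1}}<1/d$. Thus $\delta_J=0$, which gives
$\lmax(Y_r)\le\theta_{J,r}=\theta+6\sqrt{rJ}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

The initial bound is the argument of Ahlswede and Winter \cite{AW}. Since $\rho$
is non--trivial, $\E X_i=0$. Also $\|X_i\|\le2$, so convexity gives
$\E e^{uX_i}\le\cosh(2u)\le e^{2u^2}$. Applying the Golden--Thompson inequality
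$\Tr\,e^{Y+X}\le\Tr(e^Ye^X)$ repeatedly, we get
$\E\,\Tr\,e^{uY_i}\le d\,e^{2u^2r}$. With $u=\theta/4r$ this yields
\[
\E N(Y_i,\theta)\le e^{-\theta^2/8r}.
\]
Let $J$ be the least positive integer with $2^{2^{J-1}}>d$, and choose
\[
\delta=\Big(\frac{\beta}{32r^3J}\Big)^2,\qquad
\theta=\sqrt{8r\log\frac{8r}{\beta\delta}}.
\]
For each $\omega$, the bound $\max_iN(Y_i,\theta)\le\delta$ fails with probability
at most $\beta/8$. The event in Lemma \ref{lem:square} also has probability at most
$\beta/8$. By \eqref{eq:omega}, we have
$r\Theta(h,\rho)\le\theta+6\sqrt{rJ}$ with probability at least $1-\beta$. Since
$J=O(1+\log\log(3d))$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:levels}}

We assume Proposition \ref{prop:trace}. Write $\Lambda=\Lambda(n,k)$, so that
$\log2\le\Lambda=O(\log\log n)$. We first treat $h\in S_n^r$ with
\[
s=\lceil1600/\eps^2\rceil,\qquad r=s\lceil C'\Lambda\rceil,
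\]
where $C'$ is large in terms of $\eps$. For large $n$ we have
$r\le(\log n)^{1/10}$.

\subsubsection*{Choosing the length of the tuples}

Let $\rho$ have level $\kappa\in[1,k]$, character $\chi$ and dimension $d$. Put
\[
\ell=\begin{cases}\lceil\kappa/2\rceil&\text{if }\kappa\le n/m_0,\\
\lfloor n/m_0^2\rfloor&\text{if }\kappa>n/m_0,\end{cases}
\qquad\qquad t=t(\ell).
\]
Then $1\le\ell\le\min(k,n/m_0)$. We claim that, for all $g\in S_n$,
\begin{equation}\label{eq:compare}
|\chi(g)|/d\le e^t\tau_\ell(g)+e^{-2rt}.
\end{equation}

Suppose first that $m=n/\kappa\ge m_0$, so that $t(\kappa)/2\le t\le t(\kappa)$.
Apply Lemma \ref{lem:character} and \eqref{eq:binomial} with $\eta=6m^{-1/2}$. The
choice of $m_0$ gives $\eta\kappa\le t$ and
$(4\eta)^{\kappa/2}\le m^{-\kappa/8}\le e^{-2rt}$, as required.

Suppose next that $\kappa>n/m_0$, and write $\phi=\fix(g)/n$. Theorem
\ref{thm:roichman} gives $|\chi(g)|/d\le e^{-c\kappa(1-\phi)}$, where $c=b(1-q)$.
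This is at most $\phi^{c\kappa/2}$ if $\phi\ge\frac12$, and at most
$e^{-c\kappa/2}$ otherwise. Both $\ell$ and $2rt$ are at most
$2\kappa(\log m_0)/m_0$, which is less than $c\kappa/2$ once $C'$ is large. This
proves \eqref{eq:compare}.

\subsubsection*{Applying the squaring lemma}

Assume that the conclusion of Proposition \ref{prop:trace} holds. Expand
$e^{tY_i}$ as a sum over words, take absolute values, and use \eqref{eq:compare}.
For all $\omega$ and $i\le r$, we get
\[
\frac1d\Tr\,e^{tY_i}\le e^t\tau_\ell\big(e^{tA_r}\big)+1
\le2e^{(\theta(\ell)+1)t}.
\]
Hence $N(Y_i,\theta(\ell)+3)\le2e^{-2t}\le e^{-t}$.

We apply Lemma \ref{lem:square} with $\delta=e^{-t}$, and with $J$ the least
positive integer such that $2^{J-1}t>\kappa\log n$. This is allowed because
$d\le n^\kappa$. If $\kappa\le n/m_0$, then
\[
\frac{\kappa\log n}t\le\frac{200r^2\log n}{\log(n/\kappa)}\le400r^2e^{\Lambda}.
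\]
If $\kappa>n/m_0$, then also $k>n/m_0$, and
\[
\frac{\kappa\log n}t\le200r^2m_0^2\log n\le200r^2m_0^2\log(2m_0)\,e^{\Lambda}.
\]
In both cases $J=O(\Lambda+\log r)$.

In both cases we also have $t\ge\sqrt\kappa(\log n)^{3/4}$ for large $n$. This
follows from \eqref{eq:tlarge} in the first case, and from
$t\ge n/(200r^2m_0^2)$ in the second. So the events in Lemma \ref{lem:square}, over
all $\rho$ and $\omega$, have total probability at most
\[
O\big(r^3(\Lambda+\log r)\big)\sum_{\kappa\ge1}
\exp\Big(3\sqrt\kappa-\tfrac12\sqrt\kappa(\log n)^{3/4}\Big)
\le\exp\big(-(\log n)^{2/3}\big).
\]
By \eqref{eq:omega}, with probability at least $1-2\exp(-(\log n)^{2/3})$, every
$\rho$ with level in $[1,k]$ satisfies
\[
\Theta(h,\rho)\le\frac{10}{\sqrt s}+\frac7{\sqrt r}+\frac{C_0s^{3/2}\Lambda}{r}
+O\Big(\sqrt{\frac{\Lambda+\log r}{r}}\Big).
\]
The first term is at most $\eps/4$, and so is the sum of the others if $C'$ is
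large. Thus $\Theta(h,\rho)\le\eps/2$.

\subsubsection*{Even permutations and longer tuples $h$}

Conditioning on $h\in\Alt(n)^r$ multiplies the probability of failure by at most
$2^r=(\log n)^{O_\eps(1)}$, so it still tends to $0$. Finally, let $h$ have length
$r'\ge r$. The average of the $\rho(h_i)$ is the mean of the corresponding averages
over all sub--tuples of length $r$. So $\max_\rho\Theta(h,\rho)$ is at most
$\eps/2$ plus the proportion of sub--tuples for which the bound $\eps/2$ fails.
This proportion has expectation $o(1)$, and Markov's inequality completes the
proof. \qed

\section{Bounding the traces on tuples}\label{sec:traces}

We prove Proposition \ref{prop:trace} by induction on the length of the tuples. A
trace bound at one length will show that small sets of longer tuples expand, and
this in turn gives a trace bound at the new length.

\subsection{From small sets to traces}

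\begin{lem}\label{lem:heat}
Let $A=A_i$ with $i\le r$ act on $\ell^2(\Omega)$, where $\Omega=[n]^k$. Let
$t\ge2$ and $\theta\ge0$, and let $B\subset\Omega$ satisfy
$|B|\le e^{-3rt}|\Omega|$. Suppose that $\lmax(A_U)\le\theta$ for every non--empty
$U\subset\Omega\setminus B$ with $|U|\le e^{3rt}$. Then
$\tau_k(e^{tA})\le e^{(\theta+1)t}$.
\end{lem}

\begin{proof}
Write $\Tr\,e^{tA}$ as a weighted count of closed walks. At most
$(l+1)|B|(2r)^l$ walks of length $l$ visit $B$. Together they contribute at most
$(1+2rt)e^{-rt}\le2$ to $\tau_k(e^{tA})$.

The other walks are counted by $\Tr\,e^{tA'}$, where $A'=A_{\Omega\setminus B}$.
Fix $v\notin B$, and put $u=u_\sigma=e^{\sigma A'}\delta_v$ for
$0\le\sigma\le t/2$. Then $u\ge0$ and $\|u\|_1\le e^{rt}$. Let $f$ agree with $u$
where $u>e^{-2rt}$, and vanish elsewhere. The support of $f$ has size at most
$e^{3rt}$, so
\[
\langle u,A'u\rangle=\langle f,A'f\rangle+\langle u-f,A'(u+f)\rangle
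\le\theta\|u\|^2+e^{-2rt}\cdot4re^{rt}.
\]
Therefore $\frac{d}{d\sigma}\|u_\sigma\|^2\le2\theta\|u_\sigma\|^2+8re^{-rt}$, and
\[
e^{tA'}(v,v)=\|u_{t/2}\|^2\le e^{\theta t}(1+4rte^{-rt})\le3e^{\theta t}.
\]
In total, $\tau_k(e^{tA})\le5e^{\theta t}\le e^{(\theta+1)t}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:trace}}

The expansion of small sets comes from the following deterministic lemma. Adding
$s$ generators could raise the top eigenvalue of a set by $2s$. The lemma gives
conditions under which the rise is only $O(\sqrt s)$.

\begin{lem}\label{lem:prune}
Let $A=A_i$ and $X=\sum_{a=1}^s(x_a+x_a^{-1})$ act on $\ell^2(\Omega)$, where
$\Omega=[n]^k$ and $x_1,\dots,x_s\in S_n$. Let $t>5\log(2s)$, $j\ge1$ and
$\theta\ge0$. For reduced $y$ of length $j$, put
$T_y=e^{tA/2}y_1\cdots e^{tA/2}y_j$. Suppose that $U\subset\Omega$ satisfies
$1\le|U|\le e^{tj}$ and
\begin{equation}\label{eq:good}
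\sum_{y\ \mathrm{reduced}}(T_yT_y^*)(v,v)\le e^{(\theta+4)tj}
\qquad\text{for all }v\in U.
\end{equation}
If $\theta'\ge\theta+6+4s^{3/2}$ and $\lmax(A_U)\le\theta'$, then
\[
\lmax\big((A+X)_U\big)\le\theta'+10\sqrt s.
\]
\end{lem}

We postpone its proof to \S\ref{sec:prune}.

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Throughout, $n$ is larger than an absolute constant. Fix $k\le n/m_0$.

\smallskip\noindent\emph{The sequence of lengths.}
We define $k_0<\dots<k_R=k$ backwards from $k$. As long as the current value $k'$
exceeds $n^{1/5}$, we precede it by $\lceil k'(k'/n)^{1/10}\rceil$. Then
\[
\min(k,n^{1/10})\le k_0\le n^{1/5}.
\]
Writing $m=n/k_{p+1}\ge m_0$, we have
\begin{equation}\label{eq:scales}
2\le m^{1/20}\le k_{p+1}/k_p\le m^{1/10}.
\end{equation}
In particular $\log(n/k_p)\ge\frac{21}{20}\log(n/k_{p+1})$, and so
$R=O(\Lambda(n,k))$.

For $0\le p\le R$ and $i\in\{0,s,2s,\dots,r\}$, put
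\[
t_p=t(k_p),\qquad
\theta_{p,i}=4\sqrt r+\frac{10i}{\sqrt s}+p\,(7+4s^{3/2}).
\]
Let $\mathcal H_{p,i}$ be the event that
\[
\tau_{k_p}\big(e^{t_pA_i}\big)\le e^{\theta_{p,i}t_p}.
\]
It depends only on $h_1,\dots,h_i$. For a suitable absolute constant $C_0$, the
event $\mathcal H_{R,r}$ implies the required bound for $k$.

\smallskip\noindent\emph{The case $p=0$.}
Expand $e^{t_0A_r}$ as a sum over words in $r$ letters and their inverses. By
Kesten's bound \cite{Kesten}, at most $(2\sqrt{2r})^l$ words of length $l$ are
trivial in the free group. Now consider a non--trivial word of length at most
$n^{1/4}$. Lemma \ref{lem:words}, applied to its reduced form with trivial
coefficients, bounds its expected trace by
$(20n^{-3/10})^{k_0}\le n^{-k_0/4}$. Since $2rt_0\le k_0(\log n)/50$ and
$k_0\le n^{1/5}$, we get
\[
\E\,\tau_{k_0}\big(e^{t_0A_r}\big)\le e^{2\sqrt{2r}\,t_0}+e^{2rt_0}n^{-k_0/4}
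+\sum_{l>n^{1/4}}\frac{(2rt_0)^l}{l!}\le3e^{2\sqrt{2r}\,t_0}.
\]
We have $4\sqrt r\ge2\sqrt{2r}+1$, and the coefficients of $e^{t_0A_i}$ are
non--decreasing in $i$. So, with probability at least $1-3e^{-t_0}$, all of the
events $\mathcal H_{0,i}$ hold.

\smallskip\noindent\emph{The inductive step: integration.}
Fix $p<R$, and write
\[
t=t_p,\quad t'=t_{p+1},\quad k'=k_{p+1},\quad m=n/k',\quad
j=\lceil3rt'/t\rceil,\quad\eta=20j^2/m.
\]
We have $1\le t'/t\le k'/k_p\le m^{1/10}$. Hence $3rt'\le tj\le4rt'$ and
$j\le4rm^{1/10}$. Since $m\ge(10r)^{20}$, it follows that
\begin{equation}\label{eq:errors}
4\eta\le m^{-1/2},\qquad \eta k'\le t'\le tj/3,\qquad
e^{2rtj}(4\eta)^{k'/2}\le m^{8k'/100-k'/4}\le1.
\end{equation}

Let $i<r$ be a multiple of $s$. Condition on $h_1,\dots,h_i$, and suppose that
$\mathcal H_{p,i}$ holds. Define $T_y$ as in Lemma \ref{lem:prune}, with $A=A_i$
and $x_a=h_{i+a}$. We apply Corollary \ref{cor:product} with $\nu=e^{tA_i/2}$. Here
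$\nu\nu^*=e^{tA_i}$ and $|\nu|\le e^{rt}$, and $\lceil k'/2\rceil\ge k_p$ by
\eqref{eq:scales}. Using \eqref{eq:errors} and \eqref{eq:tlarge}, we obtain
\[
\E\sum_y\tau_{k'}(T_yT_y^*)\le(2s)^j\big(e^{tj/3}e^{\theta_{p,i}tj}+1\big)
\le e^{(\theta_{p,i}+1)tj}.
\]
So, with conditional probability at least $1-e^{-tj}\ge1-e^{-t_0}$,
\begin{equation}\label{eq:markov}
\sum_y\tau_{k'}(T_yT_y^*)\le e^{(\theta_{p,i}+2)tj}.
\end{equation}
Outside an event of probability at most $Rre^{-t_0}$, it is therefore true for
every $p<R$ and $i<r$ that $\mathcal H_{p,i}$ implies \eqref{eq:markov}. We now
assume this, together with all the events $\mathcal H_{0,i}$.

\smallskip\noindent\emph{The inductive step: small sets.}
Suppose that $\mathcal H_{p,i}$ holds for all $i$, and let $\Omega=[n]^{k'}$. For
$i<r$, let $B_i$ be the set of $v\in\Omega$ at which the inequality in
\eqref{eq:good} fails, with $\theta=\theta_{p,i}$. By \eqref{eq:markov},
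$|B_i|\le e^{-2tj}|\Omega|$. So the union $B$ of the $B_i$ satisfies
\[
|B|\le re^{-6rt'}|\Omega|\le e^{-3rt'}|\Omega|.
\]
Let $U\subset\Omega\setminus B$ be non--empty, with $|U|\le e^{3rt'}\le e^{tj}$. We
claim that, for $i=0,s,\dots,r$,
\[
\lmax\big((A_i)_U\big)\le\theta_{p,i}+6+4s^{3/2}.
\]
This is clear for $i=0$. Lemma \ref{lem:prune} takes us from $i$ to $i+s$, because
$\theta_{p,i+s}=\theta_{p,i}+10\sqrt s$ and $t>5\log(2s)$ by \eqref{eq:tlarge}.
Lemma \ref{lem:heat}, at time $t'$, now gives $\mathcal H_{p+1,i}$ for all $i$.

\smallskip\noindent\emph{Conclusion.}
We have shown that $\mathcal H_{R,r}$ fails with probability at most
$(3+Rr)e^{-t_0}$. Here $3+Rr\le\log n$, and by \eqref{eq:tlarge},
\[
t_0\ge2\min(k,n^{1/10})^{1/2}(\log n)^{3/4}.
\]
The sum of these probabilities over $k\le n/m_0$ is at most
$\exp(-(\log n)^{2/3})$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:prune}}\label{sec:prune}

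The matrix $(A+X)_U$ has non--negative entries, so it has a top eigenvector
$f\ge0$ with $\|f\|=1$. Let $P$ project $\ell^2(U)$ onto the eigenvectors of $A_U$
with eigenvalue greater than $\theta+6$. Put
\[
\zeta=\|f-Pf\|,\qquad D=e^{-(\theta+6)t/2}e^{tA_U/2}.
\]
Then $D$ is symmetric with non--negative entries, and $D\ge P$ as quadratic forms.
We extend functions on $U$ to $\Omega$ by zero.

\subsubsection*{A pruning procedure}

We delete points one at a time from the support of $f$. Let $f'$ be the
restriction of $f$ to the points that remain. A remaining point $v$ may be deleted
if one of the following holds:
\begin{itemize}
\item[(1)] $(Df')(v)<f(v)/2s$;
\item[(2)] at most one of the $2s$ letters $z$ satisfies $f'(vz)\ge f(v)/2s$.
\end{itemize}
We claim that the procedure deletes every point. Suppose instead that it stops
with $f'\ne0$. Let $K=e^{-(\theta+6)t/2}e^{tA/2}$, which dominates $D$ entry by
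entry. Since neither rule applies, for every letter $z_0$ we have the pointwise
inequalities
\[
Kf'\ge\frac{f'}{2s},\qquad\sum_{z\ne z_0}zf'\ge\frac{f'}{2s}.
\]
It follows by induction on $l$ that, for every letter $z_0$,
\[
\sum_{\substack{(y_1,\dots,y_l)\ \mathrm{reduced}\\ y_1\ne z_0}}
Ky_1Ky_2\cdots Ky_l\,f'\ \ge\ (2s)^{-2l}f'.
\]
Take $l=j$, and evaluate at a point $v$ where $f'$ is largest. This gives
\[
\sum_y\sum_{v'\in U}T_y(v,v')\ge(2s)^{-2j}e^{(\theta+6)tj/2}.
\]
The sum has at most $(2s)^je^{tj}$ terms. By \eqref{eq:good}, the sum of their
squares is at most $e^{(\theta+4)tj}$. The Cauchy--Schwarz inequality then gives
$e^t\le(2s)^5$, contrary to our hypothesis. This proves the claim.

\subsubsection*{Points deleted by the first rule}

Let $f_v$ be the function $f'$ just before $v$ is deleted. Let $U_1$ be the set of
points for which (1) held at the time of deletion, and let $f_1$ be the restriction
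of $f$ to $U_1$. Assigning each pair of points to the one deleted first, we find
\[
\|Pf_1\|^2\le\langle f_1,Df_1\rangle\le2\sum_{v\in U_1}f(v)(Df_v)(v)
\le\frac{\|f_1\|^2}{s}.
\]
On the other hand, $\|f_1\|^2=\langle f_1,f\rangle\le\|Pf_1\|+\zeta\|f_1\|$. Hence
\begin{equation}\label{eq:first}
\|f_1\|\le s^{-1/2}+\zeta.
\end{equation}

\subsubsection*{The contribution of the new generators}

The same assignment of pairs gives
\[
\langle f,Xf\rangle\le2\sum_vf(v)(Xf_v)(v),
\]
where $v$ runs over the support of $f$. The points of $U_1$ contribute at most
$\langle f_1,Xf\rangle\le2s\|f_1\|$ to the sum. Every other point satisfied (2)
when it was deleted, so that $(Xf_v)(v)\le f(v)+\max_zf(vz)$. Since
$\sum_v\max_zf(vz)^2\le2s$, these points contribute at most $1+\sqrt{2s}$. By
\eqref{eq:first},
\[
\langle f,Xf\rangle\le4s(s^{-1/2}+\zeta)+2+2\sqrt{2s}\le4s\zeta+9\sqrt s.
\]
The definition of $P$ and the hypotheses on $\theta'$ give
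\[
\langle f,Af\rangle\le\theta'(1-\zeta^2)+(\theta+6)\zeta^2
\le\theta'-4s^{3/2}\zeta^2.
\]
Adding the last two bounds and using $4s\zeta-4s^{3/2}\zeta^2\le\sqrt s$, we
conclude that $\langle f,(A+X)f\rangle\le\theta'+10\sqrt s$. This proves Lemma
\ref{lem:prune}, and with it Proposition \ref{prop:trace} and Theorems
\ref{thm:levels} and \ref{thm:cayley}. \qed

\end{document}
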